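# The sharp $L^p$ range of the Bergman projection on bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when a weighted Bergman projection on an irreducible bounded symmetric domain is bounded on a weighted $L^p$ space, $1<p<\infty$. For tube domains this proves the conjecture of Békollé, Bonami, Garrigós, Ricci and Sehba in every rank. The main tool is a decoupling inequality on the nilpotent Shilov boundary of a Siegel domain, which we prove using entropy. As an application we find the exact range of the atomic decompositions of Christensen and Ólafsson.

## 1. Introduction

Let $D$ be an irreducible bounded symmetric domain in its circled realization, with rank $r$ and multiplicities $a,b$. Put
$$m=(r-1)a/2,\qquad d=1+m+b,\qquad g=2+2m+b .$$
Then $\dim D=rd$, the genus is $g$, and $D$ is of tube type exactly when $b=0$. The Bergman kernel is a multiple of $h(z,w)^{-g}$, where $h$ is a polynomial in $z,\bar w$ with $h(z,0)=1$.

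Let $L^p_\alpha=L^p(D,h(z,z)^{\alpha-g}dz)$, with norm $\|\cdot\|_{p,\alpha}$, and let $A^p_\alpha$ be its holomorphic subspace. For $\gamma>g-1$, the orthogonal projection of $L^2_\gamma$ onto $A^2_\gamma$ is
$$P_\gamma f(z)=c_\gamma\int_D h(z,w)^{-\gamma}f(w)\,h(w,w)^{\gamma-g}\,dw .$$
Throughout, $1<p<\infty$, and $\alpha'$ is defined by $\alpha/p+\alpha'/p'=\gamma$. By duality, $P_\gamma$ is bounded on $L^p_\alpha$ if and only if it is bounded on $L^{p'}_{\alpha'}$. Set
$$\kappa(p)=\max\{\,g-1,\ \ 1+b+mp/2,\ \ m(p-1)\,\}.$$

**Theorem A.** *Let $\gamma>g-1$ and $\alpha\in\mathbb R$. Then $P_\gamma$ is bounded on $L^p_\alpha$ if and only if*
$$\alpha>\kappa(p)\quad\text{and}\quad\alpha'>\kappa(p').\tag{1.1}$$
*The same holds on the Siegel realization of $D$.*

Take $\alpha=\gamma=g$. For $r\ge2$, **the ordinary Bergman projection is bounded on $L^p(D)$ if and only if**
$$\max(p,p')<3+\frac{2+\min(b,m)}{m}.$$
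For a reducible domain, Fubini's theorem gives the intersection of the ranges of the factors.

### Previous results

Rank one is due to Forelli and Rudin [FR]. For tube domains, take $\alpha=\gamma$ and write $\nu=\gamma-d$. Theorem A then gives the range
$$\max(p,p')<2+\frac{\nu+\min(\nu,1)}m,$$
which is Conjecture 1 of [BBGRS].

- Necessity of this range on tubes was proved in [BBGR].
- The known sufficient condition in general rank was $\max(p,p')<2+\nu/m$ [BBPR, BBGR], improving on positive-kernel estimates [BB].
- Tubes of rank two were settled using Bourgain–Demeter decoupling [BD]; see [BN, BGN].
- For non-tube domains there are partial results [N, BGN, CP]. Calzi and Peloso [CP] record that the sharp range was essentially known only for tubes over Lorentz cones.

To my knowledge, the sharp range was open for every domain of rank at least three and every non-tube domain of rank two. For example, for the unweighted projection on symmetric $3\times3$ matrices, the known range was $4/3<p<4$, and the exact range is $5/4<p<5$. For $2\times3$ matrices the exact range is $6/5<p<6$. We do not treat mixed norms.

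### Atoms

We follow Christensen and Ólafsson [CO]. Let $\pi_\gamma$ be the holomorphic discrete series representation on $A^2_\gamma$. Its space $S_\gamma$ of smooth vectors consists of the functions whose homogeneous parts have rapidly decreasing norms. Let $G$ be the unimodular Lie group of operators $e^{it}\pi_\gamma(x)$; it acts on $D$. For $x\in G$, $\psi\in S_\gamma$ and $f\in S_\gamma^*$, put
$$h(x)=h(x\cdot0,x\cdot0),\qquad W_\psi f(x)=\langle f,x\psi\rangle_\gamma .$$

**Theorem B.** *Let $\alpha,\gamma>g-1$ and $0\ne\psi\in S_\gamma$.*

1. *An element $f\in S_\gamma^*$ lies in $A^p_\alpha$ if and only if $W_\psi f\in L^p(G,h^{\alpha-\gamma p/2}dx)$, and the norms are equivalent.*
2. *Suppose also that $\alpha'>g-1$. Let $(x_l)$ be a separated, sufficiently dense family in $G$. The map $(c_l)\mapsto\sum c_l\,x_l\psi$ is bounded from $\ell^p(h(x_l)^{\alpha-\gamma p/2})$ to $A^p_\alpha$ if and only if (1.1) holds. In that case it has a bounded linear right inverse.*

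Part 1 proves the conjecture in [CO, Remark 2.2(2)] and does not need Theorem A. Part 2 is the sharp form of [CO, Theorem 2.3]. For kernel atoms, the equivalence between atomic decomposition and boundedness of projections is in [CP].

### Method

Section 2 proves an incidence inequality using entropy. Section 4 turns it into a decoupling inequality for one row of the Cholesky decomposition. Section 5 inducts over the rows. For Lorentz cones, our decoupling inequality is the $\ell^p$ form of the cone theorem of [BD], which we do not use.

Several ideas have antecedents. The use of Whitney decompositions and generalized powers comes from [BBGR], and the transference argument follows [BB]. The planar case of our incidence inequality is close to [GSW]. Submodularity for anisotropic boxes is used in [BH]. The passage from submodularity to midpoint convexity comes from discrete convex analysis [M], and the iteration resembles that of Margulis functions [EMM].

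## 2. An incidence inequality

Let $X=X_+\oplus X_0\oplus X_-$ be a real vector space with $\dim X_\pm=k$, and fix an adapted basis. Write $|\cdot|$ for the sup norm, $B$ for its unit ball, and $\lfloor\cdot\rfloor$ for the coordinatewise integer part. Put $\mathsf A_\lambda=\operatorname{diag}(\lambda,1,\lambda^{-1})$.

Let $\mathcal H$ be a homogeneous group of homogeneous dimension $Q$, with dilations $\tau\mapsto\lambda\tau$ and a left-invariant homogeneous metric $|\tau^{-1}\tau'|$. Let $\pi:\mathcal H\to SL(X)$ be a continuous representation such that
$$\pi(\lambda\tau)=\mathsf A_\lambda\pi(\tau)\mathsf A_\lambda^{-1},\qquad \pi(\tau)X_-\cap(X_0\oplus X_-)=0\quad(\tau\ne1).\tag{2.1}$$

**Proposition 2.1.** *For $q\ge1$, $\varepsilon>0$, $K\ge1$ and every finite positive measure $\mu$ on $X$,*
$$\int_{|\tau|\le1}\int_X\mu\big(v+\pi(\tau)\mathsf A_{1/K}B\big)^q\,dv\,d\tau\lesssim_\varepsilon K^{(k(q-1)-Q)_++\varepsilon}\int_X\mu(v+B)^q\,dv .$$

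Let $L$ be a large power of $2$, and put $\ell=\log L$. Constants in this section are independent of $L$ unless indicated. We write $H$ for Shannon entropy and $I$ for mutual information.

For a finitely valued random vector $v\in X$ and $M\in GL(X)$, define
$$\Psi(M)=\ell^{-2}\int_0^{\ell^2}H\big(\lfloor e^{-y}M^{-1}v\rfloor\big)\,dy .$$
Define $\Psi(M\mid j)$ in the same way with conditional entropy, allowing $M$ to depend on $j$.

Suppose $MB$ is covered by $N$ translates of $M'B$. Then $\lfloor M^{-1}v\rfloor$ determines $\lfloor M'^{-1}v\rfloor$ up to $O(N)$ choices, so
$$\Psi(M')\le\Psi(M)+\log N+C.\tag{2.2}$$

**Lemma 2.2.** *If $\frac12\le|\tau|\le1$ and $L^{-2}\le\lambda\le1$, then*
$$\Psi(M\mathsf A_\lambda)+\Psi(M\pi(\tau)\mathsf A_\lambda)\ge2\Psi(M)-C .$$

*Proof.* Put $Y=X_0\oplus X_-$. Applying (2.1) to $\tau$ and $\tau^{-1}$ gives
$$X=\pi(\tau)X_-\oplus(Y\cap\pi(\tau)Y)\oplus X_- .$$
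Choose $\Pi\in GL(X)$ carrying $X_+,X_0,X_-$ to these three summands. By compactness we can arrange $\|\Pi^{\pm1}\|\le C$.

The map $\Pi$ preserves the flag $X_-\subset Y$, and $\pi(\tau)^{-1}\Pi$ carries $X_+\subset X_+\oplus X_0$ to this flag. Hence, up to bounded dilations,
$$\mathsf A_\lambda B\approx\Pi\mathsf A_\lambda B,\qquad\pi(\tau)\mathsf A_\lambda B\approx\Pi\mathsf A_{1/\lambda}B .$$
Replace $v$ by $(M\Pi)^{-1}v$. By (2.2), it suffices to prove $\Psi(\mathsf A_\lambda)+\Psi(\mathsf A_{1/\lambda})\ge2\Psi(1)-C$.

For $\mathbf t\in\mathbb R^3$ let $[v]_{\mathbf t}=\lfloor\operatorname{diag}(e^{-t_1},e^{-t_2},e^{-t_3})v\rfloor$, and let $\phi(\mathbf t)=\Psi(\operatorname{diag}(e^{t_1},e^{t_2},e^{t_3}))$. The pair $[v]_{\mathbf t},[v]_{\mathbf t'}$ determines $[v]_{\mathbf t\wedge\mathbf t'}$. Each member of the pair determines $[v]_{\mathbf t\vee\mathbf t'}$ up to $O(1)$ choices. Submodularity of entropy therefore gives
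$$\phi(\mathbf t)+\phi(\mathbf t')\ge\phi(\mathbf t\wedge\mathbf t')+\phi(\mathbf t\vee\mathbf t')-C.\tag{2.3}$$

Put $s=\log(1/\lambda)\le2\ell$ and $\mathbf 1=(1,1,1)$. Then
$$\phi(\mathbf t+s\mathbf 1)-\phi(\mathbf t)=\ell^{-2}\int_0^s\Big(H([v]_{\mathbf t+(y+\ell^2)\mathbf 1})-H([v]_{\mathbf t+y\mathbf 1})\Big)dy .$$
If $|\mathbf t|\lesssim\ell$, replacing $\mathbf t$ by $0$ changes the integrand by $O(\ell)$. So this increment is independent of $\mathbf t$ up to $O(1)$.

Apply (2.3) first to $(s,0,-s),(0,s,2s)$, and then to $(s,s,0),(0,0,s)$. Cancelling one increment each time gives
$$\phi(s,0,-s)+\phi(-s,0,s)\ge\phi(0,0,-s)+\phi(0,0,s)-C\ge2\phi(0)-C'.\qquad\square$$

Let $\Lambda$ be a maximal $L^{-1}$-separated subset of $\{|\tau|\le1\}$, so $|\Lambda|\lesssim L^Q$. For $j\in\Lambda$ put $M_j=\pi(j)\mathsf A_{1/L}$.

**Lemma 2.3.** *For any random $j\in\Lambda$, possibly dependent on $v$,*
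$$H(j)+\Psi(M_j\mid j)\ge\Psi(1)+(1+k/Q)H(j\mid v)-k\ell-C\log\ell .$$

*Proof.* Let $j'$ be a conditionally independent copy of $j$ given $v$. Let $\sigma$ be the least number in $2^{\mathbb Z}$ that is at least $\max(|j^{-1}j'|,1/L)$. It takes $O(\ell)$ values. Given $j$ and $\sigma$, there are $O((\sigma L)^Q)$ choices of $j'$. Thus
$$H(j\mid v)=H(j'\mid v,j)\le H(j'\mid j)\le Q\ell-Q\,\mathbb E\log(1/\sigma)+C\log\ell.\tag{2.4}$$

Condition on $(j,j')$, and put $M=\pi(j)\mathsf A_\sigma$ and $\lambda=1/(\sigma L)$. Then
$$M_j=M\mathsf A_\lambda,\qquad M_{j'}=M\pi\big(\sigma^{-1}(j^{-1}j')\big)\mathsf A_\lambda .$$
Lemma 2.2 applies if $j\ne j'$, and its conclusion is trivial if $j=j'$. Also, $MB$ is covered by $O(\sigma^{-k})$ translates of $B$. By (2.2) and the symmetry between $j$ and $j'$,
$$\Psi(M_j\mid j,j')\ge\Psi(1\mid j,j')-k\,\mathbb E\log(1/\sigma)-C.\tag{2.5}$$

We now remove the conditioning on $j'$. Since $M_jB\subset CLB$,
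$$I(\lfloor e^{-y}M_j^{-1}v\rfloor;j'\mid j)\ge I(\lfloor e^{-y-\ell}v\rfloor;j'\mid j)-C .$$
These mutual informations lie in $[0,C\ell]$. A shift of $y$ by $\ell$ therefore changes their averages over $[0,\ell^2]$ by $O(1)$. It follows that
$$\Psi(M_j\mid j)-\Psi(M_j\mid j,j')\ge\Psi(1\mid j)-\Psi(1\mid j,j')-C .$$
Together with (2.4) and (2.5), this gives
$$\Psi(M_j\mid j)\ge\Psi(1\mid j)-k\ell+(k/Q)H(j\mid v)-C\log\ell .$$
Finally, $H(j)+\Psi(1\mid j)-\Psi(1)$ is an average of the numbers $H(j\mid\lfloor e^{-y}v\rfloor)$. Each of them is at least $H(j\mid v)$. $\square$

*Proof of Proposition 2.1.* Choose $n$ with $L^{n-1}\le K<L^n$. For $\mathbf j\in\Lambda^n$ put $M_{\mathbf j}=M_{j_1}\cdots M_{j_n}$. Define
$$Z=\sum_{\mathbf j\in\Lambda^n}\sum_{c}\mu\{v:\lfloor M_{\mathbf j}^{-1}v\rfloor=c\}^q,\qquad Z_0=\sum_c\mu\{v:\lfloor v\rfloor=c\}^q .$$
Every $\tau$ in the unit ball equals $j\cdot(L^{-1}\tau')$ for some $j\in\Lambda$ and $|\tau'|\le1$. Iterating gives $\pi(\tau)\mathsf A_{L^{-n}}=M_{\mathbf j}\pi(\tau'')$ with $|\tau''|\le1$. The set of $\tau$ with given digits $\mathbf j$ has measure $O(L^{-nQ})$.

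So the left side of the proposition is at most $C_LL^{-nQ}Z$, while the integral on the right is at least $Z_0$. To compare $Z$ and $Z_0$, we may assume that $\mu$ has bounded support. Since only finitely many grids occur, we may then assume that it has finite support.

Choose $(\mathbf j,c)$ with probability proportional to its term in $Z$. Then choose $v$ in that cell according to normalized $\mu$. Put
$$c_0=\lfloor v\rfloor,\qquad \beta=\mathbb E\log\mu(\{v\}),\qquad\Theta=H(\mathbf j\mid v).$$
By construction and by Gibbs' inequality, respectively,
$$\log Z=H(\mathbf j,c)+q\big(H(v\mid\mathbf j,c)+\beta\big),\qquad\log Z_0\ge H(c_0)+q\big(H(v\mid c_0)+\beta\big).$$
Subtracting and using the chain rule,
$$\log(Z/Z_0)\le q\Theta-(q-1)\big(H(\mathbf j,c)-H(c_0)\big).$$

Apply Lemma 2.3 to $j_i$ and $(M_{j_1}\cdots M_{j_{i-1}})^{-1}v$, conditionally on $j_1,\dots,j_{i-1}$, and sum over $i$. The sum telescopes. Since $\Psi(M)=H(\lfloor M^{-1}v\rfloor)+O(\ell^2)$, we get
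$$H(\mathbf j,c)-H(c_0)\ge(1+k/Q)\Theta-kn\ell-Cn\log\ell-C_L .$$
Hence
$$\log(Z/Z_0)\le\Theta+k(q-1)(n\ell-\Theta/Q)+Cn\log\ell+C_L .$$
Since $0\le\Theta\le n(Q\ell+C)$, this is at most $n\ell\max\{Q,k(q-1)\}+Cn\log\ell+C_L$. Choose $L$ so that $C\log\ell\le\varepsilon\ell$. $\square$

## 3. Siegel domains

### The realization

We recall standard facts from [FK2, KW, S]. Let $V$ be a simple Euclidean Jordan algebra of rank $r$, with unit $\mathbf e$ and inner product $(x|y)=\operatorname{tr}(xy)$. Write $\Delta$ for its determinant, $\mathsf P$ for its quadratic representation and $\Omega$ for its cone. The invariant measure on $\Omega$ is $d^*y=\Delta(y)^{-1-m}dy$.

The Siegel realization of $D$ is given by such a $V$ and a unital Jordan homomorphism $R:V\to\operatorname{Herm}(E)$, where $E=\mathbb C^{rb}$. Define $\Phi$ by $(\Phi(\zeta,\eta)|x)=\langle R(x)\zeta,\eta\rangle$. For $Z=(z,\zeta)$ and $\tilde Z=(\tilde z,\tilde\zeta)$ in $V_{\mathbb C}\times E$, put
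$$\rho(Z,\tilde Z)=\frac{z-\overline{\tilde z}}{2i}-\Phi(\zeta,\tilde\zeta),\qquad U=\{Z:\rho(Z,Z)\in\Omega\}.$$
On $U$, the spaces $L^p_\alpha$ and the operator $P_\gamma$ are defined with $\Delta\circ\rho$ in place of $h$. We write $\mathcal K=(\Delta\circ\rho)^{-\gamma}$.

If $r\ge2$ and $E\ne0$, the classification leaves three cases:

- **(I)** $V=\operatorname{Herm}_r(\mathbb C)$, $E=\mathbb C^{r\times b}$ and $R(x)\zeta=x\zeta$.
- **(II)** $V=\operatorname{Herm}_r(\mathbb H)$, $E=\mathbb H^r$ and $R(x)\zeta=x\zeta$.
- **(V)** $V$ is the spin factor of dimension $8$, and $E=\mathbb C^8$ is a spinor module.

The nilpotent group $\mathcal N=V\times E$ acts, preserving $\rho$, by
$$(x,\eta)\cdot(z,\zeta)=\big(z+x+2i\Phi(\zeta,\eta)+i\Phi(\eta,\eta),\ \zeta+\eta\big).$$
Write $iy$ for the point $(iy,0)$, and set $\nu=\alpha-d$. Then
$$\|F\|_{p,\alpha}^p=\int_\Omega\int_{\mathcal N}|F(n\cdot iy)|^p\,dn\ \Delta(y)^\nu\,d^*y .$$
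For $y\in\Omega$, the linear automorphism $s_y=(\mathsf P(y^{1/2}),R(y^{1/2}))$ of $U$ has Jacobian $\Delta(y)^d$ on $\mathcal N$. Every element of $\operatorname{Aut}(\Omega)_0$ lifts to a product of such maps. The operator $P_\gamma$ commutes with composition by these maps and by elements of $\mathcal N$.

### Cholesky coordinates

Let $r\ge2$ and fix a primitive idempotent $c$. We have the Peirce decompositions
$$V=\mathbb Rc\oplus W\oplus V',\qquad E=E_1\oplus E',$$
where $E_1=R(c)E$ and $\dim W=k:=2m$. A prime denotes the $V'$ component. The pair $(V',E')$ defines a domain of the same kind and of rank $r-1$, with cone $\Omega'$ and group $\mathcal N'\subset\mathcal N$.

For $w\in W$ and $\lambda>0$ there are linear automorphisms of $U$ given by
$$n_w(t,x,x';\zeta_1,\zeta')=\big(t,\ x+tw,\ x'+(2wx+tw^2)';\ \zeta_1,\ \zeta'+R(w)\zeta_1\big),$$
$$a_\lambda(t,x,x';\zeta_1,\zeta')=(\lambda^2t,\lambda x,x';\lambda\zeta_1,\zeta').$$
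The $n_w$ are the Frobenius transformations [FK2, VI.3]. They satisfy $n_wn_{\tilde w}=n_{w+\tilde w}$ and $a_\lambda n_wa_\lambda^{-1}=n_{w/\lambda}$.

Multiplication by $\xi'\in\Omega'$ is positive definite on $W$. So every $\xi\in V$ with $\xi'\in\Omega'$ is uniquely of the form
$$\xi=\big(\delta+(\xi'w|w)\big)c-2\xi'w+\xi'.\tag{3.1}$$
In the coordinates $(\delta,w,\xi')$, the adjoint maps are
$$n_{w_0}^*(\delta,w,\xi')=(\delta,w-w_0,\xi'),\qquad a_\lambda^*(\delta,w,\xi')=(\lambda^2\delta,\lambda w,\xi').$$
Moreover, $\xi\in\Omega$ exactly when $\delta>0$, and $\Delta(\xi)=\delta\,\Delta_{V'}(\xi')$.

Put $\delta_1(\xi)=\delta$. Define $\delta_2,\dots,\delta_r$ by repeating the construction on $\xi'$, with $\delta_1(\xi)=\xi$ in rank one. Write $\delta(\xi)^{\mathbf s}=\prod_j\delta_j(\xi)^{s_j}$.

The associated triangular group $T$ acts simply transitively on $\Omega$, and $\delta_j(t^*\xi)=\chi_j(t)\delta_j(\xi)$ for characters $\chi_j$ of $T$. Setting $\chi_j(t\mathbf e)=\chi_j(t)$, we have $\prod_j\chi_j=\Delta$. We use Gindikin's gamma and beta integrals [FK2, Ch. VII]:
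$$\int_\Omega e^{-(y|\xi)}\chi(y)^{\mathbf s}d^*y=C_{\mathbf s}\,\delta(\xi)^{-\mathbf s}<\infty\quad\text{if }s_j>(j-1)a/2\text{ for all }j,\tag{3.2}$$
$$\int_\Omega\Delta(y+\mathbf e)^{-s}\Delta(y)^{t}d^*y<\infty\iff t>m\text{ and }s-t>m.\tag{3.3}$$

### The phase space

Let $\mathcal G=\{n\,n_w:n\in\mathcal N,\ w\in W\}$. This is a nilpotent group, and $w(n\,n_w)=w$ defines a homomorphism $\mathcal G\to W$. We have $\mathcal G=\mathcal M\rtimes\mathcal H$, where
$$\mathcal H=\{(tc,\zeta_1)\}\subset\mathcal N,\qquad\mathcal M=\{(x+x',\zeta')\,n_w:\ x,w\in W,\ x'\in V',\ \zeta'\in E'\}.$$
The subgroup $V'$ is central in $\mathcal G$, and $\mathcal M/V'$ is the abelian group
$$X=X_+\oplus X_0\oplus X_-=\{(x,\zeta',w)\}.$$
We use exponential coordinates $(v,x')\in X\times V'$ on $\mathcal M$. The product is $(v_1+v_2,\ x_1'+x_2'+\frac12[v_1,v_2])$.

Conjugation by $a_\lambda$ acts as $\mathsf A_\lambda$ on $X$ and trivially on $V'$. On $\mathcal H$ it gives dilations of homogeneous dimension $Q=2+2b$. Let $\pi$ be the action of $\mathcal H$ on $X$ by conjugation.

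**Lemma 3.1.** *The representation $\pi$ satisfies (2.1).*

*Proof.* The first condition is immediate. Let $\tau=(tc,\zeta_1)\ne1$. The formula for $n_w$ shows that the $X_+$ component of $\tau n_w\tau^{-1}$ is $-(t+J)w$, where
$$(Jw|\tilde w)=2\operatorname{Im}\langle R(\tilde w)\zeta_1,R(w)\zeta_1\rangle .$$
We must show that $t+J$ is invertible. Since $J$ is skew, this holds if $t\ne0$.

Suppose $t=0$, so that $\zeta_1\ne0$. The map $w\mapsto R(w)\zeta_1$ is injective, because its squared Hilbert norm is $\frac12(w|w)\langle\zeta_1,\zeta_1\rangle$. So $J$ is invertible provided $R(W)\zeta_1$ is a complex subspace of $E'$.

In case (I), this space is $\mathbb C^{r-1}\otimes\zeta_1$. In case (II), it is all of $E'$ by dimension. In case (V), $E_1$ and $E'$ are the half-spin modules of $\operatorname{Spin}(W)=SU(4)$. The stabilizer $SU(3)$ of $\zeta_1$ preserves $R(W)\zeta_1$. Its only invariant subspace of real dimension $6$ in $E'=\mathbb C^3\oplus\mathbb C$ is $\mathbb C^3$. $\square$

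### Functions with compact spectrum

We say that $F$ has *spectrum in* a compact set $S\subset V$ if
$$F(z,\zeta)=\int_Ve^{i(z|\xi)}\phi(\xi,\zeta)\,d\xi,$$
where $\phi$ is smooth, holomorphic in $\zeta$, and zero for $\xi\notin S$. We write $\|F\|_p$ for the $L^p(\mathcal N)$ norm of $n\mapsto F(n\cdot0)$.

Composition with an element of $\mathcal N$ preserves $S$. Composition with a linear automorphism $s$ replaces $S$ by $s^*S$. Fourier multipliers in $z$ act on $L^p(\mathcal N)$ by convolution in the central variable.

If $S$ lies in a fixed bounded set, then for every $N$,
$$|F(0)|^2\lesssim_N\int_{|\zeta|\le1}\int_V|F((x,\zeta)\cdot0)|^2(1+|x|)^{-N}dx\,d\zeta.\tag{3.4}$$
Indeed, $F(0)$ is a mean of the values $F(0,\zeta)$. Each of these is obtained from $x\mapsto F(x+i\Phi(\zeta,\zeta),\zeta)$ by the multiplier $e^{(\Phi(\zeta,\zeta)|\xi)}$ times a fixed cutoff. The kernels of these multipliers are uniformly Schwartz, so Cauchy–Schwarz gives (3.4).

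## 4. Decoupling

Put
$$\Gamma(x)=\max\{0,\ x(p/2-1),\ x(p-2)-1-b\}.$$
Let $r\ge2$ and identify $W$ with $\mathbb R^k$. Fix $A\ge2$ and a compact set $S'\subset\Omega'$. A *system* is a finite family $(F_\theta)_{\theta\in\mathbb Z^k}$ in which $F_\theta$ has spectrum in
$$\{(\delta,w,\xi'):\ 0\le\delta\le A,\ |w-\theta|\le A,\ \xi'\in S'\}.$$

**Theorem 4.1.** *For $p\ge2$, $\varepsilon>0$, $N\ge1$ and every system,*
$$\Big\|\sum_{|\theta|\le N}F_\theta\Big\|_p^p\lesssim_\varepsilon N^{2\Gamma(m)+\varepsilon}\sum_\theta\|F_\theta\|_p^p .$$

*Proof.* Assume the right side is finite. Put $q=p/2$ and let $K$ be a large integer. Until Step 5, all constants are independent of $K$.

Let $G_\vartheta=\sum_{\lfloor\theta/K\rfloor=\vartheta}F_\theta$, and define functions on $\mathcal G$ by
$$u(\mathbf g)=|F_{\lfloor w(\mathbf g)\rfloor}(\mathbf g\cdot0)|^2,\qquad u_K(\mathbf g)=|G_{\lfloor w(\mathbf g)/K\rfloor}(\mathbf g\cdot0)|^2 .$$
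Then $\int_{\mathcal G}u^q=\sum\|F_\theta\|_p^p$. The family $(G_\vartheta\circ a_{1/K})$ is again a system, with the same $A$ and $S'$. Its associated function is
$$\tilde u(\mathbf g)=u_K(a_{1/K}\,\mathbf g\,a_K).$$
We compare $\tilde u$ with $u$ in a norm adapted to $K$.

**Step 1: the norm.** For bounded $\mathbf E\subset\mathcal M$ and $f\ge0$ on $\mathcal G$, set
$$\|f\|_{\mathbf E}=\Big(\int_{\mathcal G}\Big(\int_{\mathbf E}f(\mathbf gn)\,dn\Big)^qd\mathbf g\Big)^{1/q}.$$
This is subadditive in both $f$ and $\mathbf E$. By unimodularity it is unchanged by left translation of $\mathbf E$, and $\|f(\cdot\,\mathbf h)\|_{\mathbf E}=\|f\|_{\mathbf h^{-1}\mathbf E\mathbf h}$. Let
$$\mathbf B=\{(v,x'):|v|\le K,\ |x'|\le K^4\},\qquad\mathbf B'=a_{1/K}\mathbf B\,a_K .$$
Thus $\mathbf B'=\{|x|\le1,\ |\zeta'|\le K,\ |w|\le K^2,\ |x'|\le K^4\}$. A change of variables gives
$$\|\tilde u\|_{\mathbf B}^q=K^Q\|u_K\|_{\mathbf B'}^q.\tag{4.1}$$

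For $s\ge1$, the linear dilate $s\mathbf B$ is covered by $O(s^C)$ left translates of $\mathbf B$. Also, $\mathbf h^{-1}\mathbf B\mathbf h\subset Cs\mathbf B$ for $\mathbf h\in s\mathbf B$. Both facts follow from the group law and pass to $\mathbf B'$ by conjugation. So for $\mathbf E\in\{\mathbf B,\mathbf B'\}$,
$$\|f\|_{s\mathbf E}+\|f(\cdot\,\mathbf h)\|_{\mathbf E}\lesssim s^C\|f\|_{\mathbf E}\qquad(\mathbf h\in s\mathbf E).\tag{4.2}$$

Let $|\mathbf h|$ be the distance to the identity in a left-invariant Riemannian metric on $\mathcal G$. Conjugation by $\mathbf h$ is linear on $X\times V'$, fixes $V'$, and has norm polynomially bounded in $|\mathbf h|$. Hence
$$\|f(\cdot\,\mathbf h)\|_{\mathbf B}\lesssim(1+|\mathbf h|)^C\|f\|_{\mathbf B}\qquad(\mathbf h\in\mathcal G).\tag{4.3}$$

**Step 2: local constancy.** For a large fixed $N_0$, put
$$u^*(\mathbf g)=\int_{\mathcal G}u(\mathbf{gh})(1+|\mathbf h|)^{-N_0}d\mathbf h .$$
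The function $F_{\lfloor w(\mathbf g)\rfloor}\circ\mathbf g$ has spectrum in a fixed bounded set. Apply (3.4) to it, and integrate over the unit cube of $w_0$ for which $\lfloor w(\mathbf g)+w_0\rfloor=\lfloor w(\mathbf g)\rfloor$. This gives $u\lesssim u^*$. The triangle inequality for $|\cdot|$ and (4.3) then give
$$u(\mathbf{gh})\lesssim u^*(\mathbf g)\quad(|\mathbf h|\lesssim1),\qquad\|u^*\|_{\mathbf B}\lesssim\|u\|_{\mathbf B}.\tag{4.4}$$
In particular,
$$\|u\|_{L^q}\lesssim\|u\|_{\mathbf B}\le|\mathbf B|\,\|u\|_{L^q}.\tag{4.5}$$

**Step 3: orthogonality.** Fix $\mathbf g$, and consider the $\theta$ with $\lfloor\theta/K\rfloor=\lfloor w(\mathbf g)/K\rfloor$. The restriction of $F_\theta\circ\mathbf g$ to $W\oplus V'$ has Fourier support in
$$\{(-2\xi'w,\xi'):\ \xi'\in S',\ |w-\theta+w(\mathbf g)|\le A\}.$$
Here $|w|\lesssim K$. Suppose two points of such sets differ by $O(1)$ in $W$ and by $O(1/K)$ in $V'$. Then their values of $w$ differ by $O(1)$, and hence so do their indices $\theta$.

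Take a Schwartz function $\omega$ on $W\oplus V'$ with compact Fourier support and $|\omega|\ge1$ on the unit ball. After multiplication by $\omega(x,x'/K)$, the restrictions have boundedly overlapping Fourier supports. Write $\mathbf h=(x+Kx',0)\in\mathcal N$. Plancherel's theorem gives
$$\int_{|x|,|x'|\le1}u_K(\mathbf{gh})\,dx\,dx'\lesssim\iint|\omega(x,x')|^2\int_{|w|\le K}u(\mathbf{gh}\,n_w)\,dw\,dx\,dx' .$$

Call the left side $\bar u(\mathbf g)$. There $\mathbf h\in\mathbf B'$, so $\mathbf B'\subset(C\mathbf B')\mathbf h$, and therefore $\|u_K\|_{\mathbf B'}\lesssim\|\bar u\|_{C\mathbf B'}$. On the right side, $\mathbf hn_w\in C(1+|x|+|x'|)\mathbf B'$. Minkowski's inequality and (4.2) give
$$\|u_K\|_{\mathbf B'}\lesssim K^k\|u\|_{\mathbf B'}.\tag{4.6}$$

**Step 4: incidences.** For $\tau$ in the unit ball of $\mathcal H$, (4.4) gives
$$\|u\|_{\mathbf B'}=\|u(\cdot\,\tau)\|_{\tau\mathbf B'\tau^{-1}}\lesssim\|u^*\|_{\tau\mathbf B'\tau^{-1}} .$$
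The set $\tau\mathbf B'\tau^{-1}$ lies in $K\pi(\tau)\mathsf A_{1/K}B\times\{|x'|\le CK^4\}$. For a large constant $C_1$, define a measure on $X$ by
$$d\mu_{\mathbf g}(v)=1_{|v|\le C_1K^2}\Big(\int_{|x'|\le C_1K^4}u^*(\mathbf g\,(v,x'))\,dx'\Big)dv .$$
Brackets of vectors of size $O(K^2)$ have size $O(K^4)$. Therefore
$$1_{|v|\le K^2}\int_{\tau\mathbf B'\tau^{-1}}u^*(\mathbf g\,(v,0)\,n)\,dn\le\mu_{\mathbf g}\big(v+K\pi(\tau)\mathsf A_{1/K}B\big),$$
$$\mu_{\mathbf g}(v+KB)\le1_{|v|\le CK^2}\int_{C\mathbf B}u^*(\mathbf g\,(v,0)\,n)\,dn .$$
By scaling, Proposition 2.1 holds with $KB$ in place of $B$. Apply it to $\mu_{\mathbf g}$ and integrate in $\mathbf g$. By right invariance of Haar measure, the $v$ integrals contribute comparable factors to the two sides. Using (4.2) and (4.4), we obtain
$$\|u\|_{\mathbf B'}^q\lesssim_\varepsilon K^{(k(q-1)-Q)_++\varepsilon/2}\|u\|_{\mathbf B}^q.\tag{4.7}$$

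**Step 5: iteration.** We have $k(q-1)+(k(q-1)-Q)_+=2\Gamma(m)$. Fix $K$ large in terms of $\varepsilon$. Then (4.1), (4.6) and (4.7) give
$$\|\tilde u\|_{\mathbf B}^q\le K^{Q+k+2\Gamma(m)+\varepsilon}\|u\|_{\mathbf B}^q .$$
After composing with some $n_w$, $w\in\mathbb Z^k$, we may assume that all indices lie in $[0,K^n)^k$, where $K^n\lesssim_KN$. After $n$ iterations the system consists of the single function $(\sum F_\theta)\circ a_{K^{-n}}$. The $p$-th power of its norm is $K^{n(Q+k)}\|\sum F_\theta\|_p^p$. Applying (4.5) at the first and last stages proves the theorem. $\square$

## 5. Sufficiency on the Siegel domain

For $\xi\in\Omega$ let $\mathcal B(\xi,A)=\{\eta:A^{-1}\xi\le\eta\le A\xi\}$. These compact sets are the balls of an $\operatorname{Aut}(\Omega)$-invariant metric. A *lattice* is a maximal set of points none of which lies in the ball $\mathcal B(\cdot,2)$ about another.

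An *$A$-family* is a finite family $(\xi_l,F_l)$ such that $F_l$ has spectrum in $\mathcal B(\xi_l,A)$ and each ball $\mathcal B(\xi,2)$ contains at most $A$ of the $\xi_l$. Put $m_j=(r-j)a/2$.

**Proposition 5.1.** *Let $\mu_j>\Gamma(m_j)$ for $1\le j\le r$. Every $A$-family with $\operatorname{tr}\xi_l\le A$ satisfies*
$$\Big\|\sum F_l\Big\|_p^p\lesssim\sum\delta(\xi_l)^{-\boldsymbol\mu}\|F_l\|_p^p .$$

*Proof.* Choose $\phi\in C_c^\infty(\Omega)$ equal to $1$ on $\mathcal B(\mathbf e,A)$, and put $\phi_l=\phi\circ\mathsf P(\xi_l^{-1/2})$. These multipliers have bounded overlap, and their kernels have equal $L^1$ norms. So $(f_l)\mapsto\sum\check\phi_l*f_l$ is bounded from $\ell^p(L^p)$ to $L^p$ for $p=1,2$. Interpolation settles the case $p\le2$, since $\delta_j(\xi_l)\le A$.

For $p>2$ we induct on $r$. If $r=1$, each dyadic interval contains $O(1)$ of the $\xi_l$, and Hölder's inequality suffices.

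Let $r\ge2$. Assign to each $l$ a point $\eta$ of a lattice in $\Omega'$ with $\xi_l'\in\mathcal B(\eta,2)$. Let $G_\eta$ be the sum of the $F_l$ assigned to $\eta$. The projection $\xi\mapsto\xi'$ preserves order. So for $n\in\mathcal N$, the restriction of $G_\eta\circ n$ to $V'_{\mathbb C}\times E'$ has spectrum in $\mathcal B(\eta,2A)$. Apply the induction hypothesis and integrate over $\mathcal N/\mathcal N'$ to get
$$\Big\|\sum F_l\Big\|_p^p\lesssim\sum_\eta\prod_{j\ge2}\delta_j(c+\eta)^{-\mu_j}\,\|G_\eta\|_p^p .$$
If $l$ is assigned to $\eta$, then $\delta_j(c+\eta)\approx\delta_j(\xi_l)$ for $j\ge2$. It remains to prove
$$\|G_\eta\|_p^p\lesssim\sum_{l\text{ assigned to }\eta}\delta_1(\xi_l)^{-\mu_1}\|F_l\|_p^p.\tag{5.1}$$

The map $\mathsf P(c+\eta^{-1/2})$ preserves $(\xi|c)$ and $\delta_1(\xi)$. So we may assume that $\eta$ is the unit of $V'$ and that $(\xi_l|c)\le A$. By (3.1), the coordinates of $\xi_l$ then satisfy $\delta_1(\xi_l)\le A$ and $|w_l|\lesssim1$.

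For dyadic $N\ge1$, consider the $l$ with $A/4<N^2\delta_1(\xi_l)\le A$. Put $\theta_l=\lfloor Nw_l\rfloor$. The points $n_{\theta_l}^*a_N^*\xi_l$ lie in a fixed compact subset of $\Omega$. Hence each value of $\theta_l$ occurs $O(1)$ times, and the functions $F_l\circ a_N$ split into $O(1)$ systems with fixed parameters and $|\theta_l|\lesssim N$.

Theorem 4.1 decouples this group with constant $N^{2\Gamma(m)+\varepsilon}$. Since $\mu_1>\Gamma(m)$, Hölder's inequality in $N$ gives (5.1). $\square$

**Proposition 5.2.** *If $\alpha>\kappa(p)$, every $A$-family satisfies*
$$\Big\|\sum F_l\Big\|_{p,\alpha}^p\lesssim\sum\Delta(\xi_l)^{-\nu}\|F_l\|_p^p .$$

*Proof.* The hypothesis says that $\nu>\max\{m,\Gamma(m)\}$. The function $x\mapsto m-x+\Gamma(x)$ is convex, and its values at $0$ and $m$ are $m$ and $\Gamma(m)$. So it is less than $\nu$ on $[0,m]$. We can therefore choose $\mu_j>\Gamma(m_j)$ with
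$$\nu-\mu_j>m-m_j=(j-1)a/2.\tag{5.2}$$

The function $F_l(\cdot+i\mathbf e)$ is obtained from $F_l$ by the multiplier $e^{-(\mathbf e|\xi)}\phi_l(\xi)$. A linear change of variables turns this into $e^{-(\xi_l|\xi)}\phi(\xi)$. Hence, for some $c_0>0$,
$$\|F_l(\cdot+i\mathbf e)\|_p^p\lesssim e^{-2c_0\operatorname{tr}\xi_l}\|F_l\|_p^p .$$

Split the family into the classes $\operatorname{tr}\xi_l\le1$ and $2^{n-1}<\operatorname{tr}\xi_l\le2^n$, $n\ge1$. Apply Proposition 5.1 to each class after a scalar dilation. The loss $2^{Cn}$ is absorbed by the exponential. With $F=\sum F_l$, this proves the case $y=\mathbf e$ of
$$\|F(\cdot+iy)\|_p^p\lesssim\sum_l\chi(y)^{-\boldsymbol\mu}\delta(\xi_l)^{-\boldsymbol\mu}e^{-c_0(y|\xi_l)}\|F_l\|_p^p .$$
For $y=t\mathbf e$ with $t\in T$, apply that case to the $A$-family $(t^*\xi_l,F_l\circ t)$. Finally, integrate against $\Delta(y)^\nu d^*y$, using (3.2) and (5.2). $\square$

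**Proof that (1.1) is sufficient on $U$.** Take a lattice $(\xi_l)$ in $\Omega$. Take a partition of unity $\psi_l\ge0$ such that the functions $\psi_l\circ\mathsf P(\xi_l^{1/2})$ are bounded in $C_c^\infty(\Omega)$. By (3.2) and analytic continuation, $\mathcal K=\sum\mathcal K_l$ locally uniformly on $U\times U$, where
$$\mathcal K_l(Z,\tilde Z)=C\int_\Omega\psi_l(\xi)\,e^{-2(\rho(Z,\tilde Z)|\xi)}\Delta(\xi)^\gamma\,d^*\xi .$$
These kernels are Hermitian and $\mathcal N$-invariant. The function $\Delta(\xi_l)^{-\gamma}\mathcal K_l((x,\zeta)\cdot0,0)$ is a uniformly Schwartz function of $s_{\xi_l}(x,\zeta)$. Thus
$$\int_{\mathcal N}|\mathcal K_l(n\cdot0,0)|\,dn\lesssim\Delta(\xi_l)^{\gamma-d}.\tag{5.3}$$

Let $f\in C_c(U)$, and take finitely many $u_l\in C_c(\mathcal N)$. Set
$$F_l=\int_U\mathcal K_l(\cdot,Z)f(Z)\,\Delta(\rho(Z,Z))^{\gamma-g}dZ,\qquad G_l=\int_{\mathcal N}\mathcal K_l(\cdot,n\cdot0)\,u_l(n)\,dn .$$
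Both have spectrum in $\operatorname{supp}\psi_l$. By (5.3), $\|G_l\|_{p'}\lesssim\Delta(\xi_l)^{\gamma-d}\|u_l\|_{p'}$. Use Fubini's theorem, Hölder's inequality and Proposition 5.2 for $(p',\alpha')$ to get
$$\Big|\sum_l\int_{\mathcal N}F_l(n\cdot0)\overline{u_l(n)}\,dn\Big|\le\|f\|_{p,\alpha}\Big\|\sum G_l\Big\|_{p',\alpha'}\lesssim\|f\|_{p,\alpha}\Big(\sum\Delta(\xi_l)^{\nu p'/p}\|u_l\|_{p'}^{p'}\Big)^{1/p'}.$$
By duality, $\sum\Delta(\xi_l)^{-\nu}\|F_l\|_p^p\lesssim\|f\|_{p,\alpha}^p$.

Pointwise, $P_\gamma f$ is a constant multiple of $\sum F_l$. Proposition 5.2 for $(p,\alpha)$ and Fatou's lemma give $\|P_\gamma f\|_{p,\alpha}\lesssim\|f\|_{p,\alpha}$. $\square$

## 6. Necessity and transference

Suppose that $P_\gamma$ is bounded on $L^p_\alpha(U)$, and hence on $L^{p'}_{\alpha'}(U)$. We extend the two obstructions known for tubes. Scaling by $s_{y+\tilde y}$ shows that
$$\int_{\mathcal N}|\mathcal K(n\cdot iy,i\tilde y)|^s\,dn=C_s\,\Delta(y+\tilde y)^{d-s\gamma},\qquad C_s\in(0,\infty].\tag{6.1}$$

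**Integrability of the kernel.** By the mean value property, there is $\varphi\in C_c(U)$ with $P_\gamma\varphi=\mathcal K(\cdot,i\mathbf e)$. So this kernel lies in $L^p_\alpha$. By (6.1) and (3.3), $\nu>m$ and $p\gamma-\alpha>m$. These inequalities say that $\alpha>g-1$ and $\alpha'>m(p'-1)$. By symmetry, $\alpha'>g-1$ and $\alpha>m(p-1)$.

**The square function.** We show that $\alpha>1+b+mp/2$; the condition on $\alpha'$ follows by symmetry. We may assume $q=p/2>1$, since otherwise the claim follows from $\alpha>g-1$.

Take finitely many lattice points $y_l\ge\mathbf e/2$ and numbers $c_l\ge0$. Put $\varphi_{n,l}=\varphi\circ(n\,s_{y_l})^{-1}$, so that
$$P_\gamma\varphi_{n,l}=\Delta(y_l)^\gamma\,\mathcal K(\cdot,n\cdot iy_l).$$
Let $O_t$ be the ball of radius $t$ for a left-invariant homogeneous metric on $\mathcal N$. By the Marcinkiewicz–Zygmund theorem, a bounded operator on $L^p$ is bounded on Hilbert-valued $L^p$. Hence
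$$\Big\|\sum_l\frac{c_l}{\Delta(y_l)^d}\int_{O_{2t}}|P_\gamma\varphi_{n,l}|^2dn\Big\|_{q,\alpha}^q\lesssim\Big\|\sum_l\frac{c_l}{\Delta(y_l)^d}\int_{O_{2t}}|\varphi_{n,l}|^2dn\Big\|_{q,\alpha}^q .$$

For large $t$, the $l$-th summand on the right is $O(c_l)$ and is supported in $O_{3t}\cdot i\mathcal B(y_l,C)$. So the right side is $\lesssim|O_t|\sum c_l^q\Delta(y_l)^\nu$. By (6.1), for large $t$ the $l$-th summand on the left is $\gtrsim c_l$ on $O_t\cdot i\mathcal B(\mathbf e,2)$. Therefore
$$\Big(\sum c_l\Big)^q\lesssim\sum c_l^q\,\Delta(y_l)^\nu .$$
Take $c_l=\Delta(y_l)^{-\nu/(q-1)}$. Then $\sum c_l\lesssim1$, uniformly in the finite set of points. It follows that
$$\int_{\mathbf e+\Omega}\Delta(y)^{-\nu/(q-1)}d^*y<\infty .$$
By (3.3), $\nu>m(q-1)$, which is the claim. This proves Theorem A on $U$.

**Transference.** We use the standard properties of the Cayley transform $\mathbf c:U\to D$ [KW]. For some point $e_0$ of the Shilov boundary, it extends to a homeomorphism from $\overline U$ onto $\{z\in\overline D:h(z,e_0)\ne0\}$. It satisfies
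$$h(\mathbf cZ,\mathbf c\tilde Z)=j(Z)\overline{j(\tilde Z)}\,\Delta(\rho(Z,\tilde Z)),$$
where $j$ is holomorphic and zero-free near $\overline U$. Its Jacobian is a constant multiple of $j^g$. So on bounded subsets of $U$, the two kernels and the two measures agree up to one-variable factors whose moduli are bounded above and below.

If $P_\gamma$ is bounded on $D$, then its truncation to the part of $U$ in the unit ball is bounded. The dilations $(z,\zeta)\mapsto(\lambda^2z,\lambda\zeta)$ then give boundedness on all of $U$.

Conversely, suppose $P_\gamma$ is bounded on $U$. Then $1_OP_\gamma1_O$ is bounded on $L^p_\alpha(D)$ whenever $O\subset\overline D$ is compact and $h(\cdot,e_0)$ has no zero on $O$. Here $e_0$ can be any point of the Shilov boundary, because the stabilizer of $0$ acts transitively on it.

Given $z,w\in\overline D$, the antiholomorphic polynomial $h(z,\cdot)h(w,\cdot)$ equals $1$ at $0$. It is therefore nonzero somewhere on the Shilov boundary. So $z$ and $w$ lie in the relative interior of a common set $O$.

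By compactness of $\overline D\times\overline D$, there is a finite partition $D=\bigcup D_l$ such that every $1_{D_l}P_\gamma1_{D_{l'}}$ is bounded. Summing these operators completes the proof of Theorem A. $\square$

## 7. Proof of Theorem B

Let $\mathbf L=L^p(G,h^{\alpha-\gamma p/2}dx)$. We use the following facts from [CO, §§2–5] and [CF]:

- $W_1f(x)=W_11(x)\,f(x\cdot0)$ and $|W_11|=h^{\gamma/2}$, so $\|W_1f\|_{\mathbf L}=C\|f\|_{p,\alpha}$.
- $A^p_\alpha$ embeds continuously in $S_\gamma^*$, and polynomials are dense in $A^p_\alpha$.
- Elements of $S_\gamma$ are bounded functions.
- $h(y^{-1}x)=h(x)h(y)/|h(x\cdot0,y\cdot0)|^2$.

The last identity gives $h(y)\lesssim h(xy)/h(x)\lesssim h(y)^{-1}$. So right translation by $y$ has norm $O(h(y)^{-C})$ on $\mathbf L$.

**Part 1.** Choose $y\in G$ with $(y\psi)(0)\ne0$. The average of $y\psi$ over the rotations $z\mapsto e^{it}z$ is a nonzero constant. So $W_1f$ is a multiple of an average of right translates of $W_\psi f$ over a compact set. This gives $\|f\|_{p,\alpha}\lesssim\|W_\psi f\|_{\mathbf L}$.

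For the converse, we use the Faraut–Korányi formula [FK1]. The polynomials split into irreducible components indexed by partitions $\mathbf n$. These are orthogonal in every $A^2_\gamma$. On each, the normalized squared $A^2_\gamma$ norm is the squared Fischer norm divided by
$$(\gamma)_{\mathbf n}=\prod_j\big(\gamma-(j-1)a/2\big)_{n_j}.$$
Hence $\phi\mapsto P_\gamma(h^N\phi)$ acts on that component by the scalar $C(\gamma)_{\mathbf n}/(\gamma+N)_{\mathbf n}$, whose inverse grows polynomially in $\mathbf n$. Thus $\psi=P_\gamma(h^N\psi_N)$ for some $\psi_N\in S_\gamma$, and $\psi_N$ is bounded. For polynomials $f$ it follows that
$$|W_\psi f(x)|\lesssim\int_G|W_1f(xy)|\,h(y)^{N+\gamma/2}dy .$$
For large $N$, Minkowski's inequality gives $\|W_\psi f\|_{\mathbf L}\lesssim\|f\|_{p,\alpha}$. Density and Fatou's lemma extend this to $A^p_\alpha$.

**Part 2.** Let $\mathbf L'$ be the space corresponding to $(p',\alpha')$. Suppose $G=\bigcup x_lO$, where $O$ is a small symmetric neighbourhood of the identity. Choose a measurable partition of $G$ into sets $O_l\subset x_lO$. Define
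$$\mathsf Sf=(W_\psi f(x_l))_l,\qquad\mathsf J(c_l)=\sum c_l1_{O_l}.$$
The map $\mathsf J$ is bounded from $\ell^{p'}(h(x_l)^{\alpha'-\gamma p'/2})$ to $\mathbf L'$.

Every left-invariant derivative of $W_\psi f$ has the form $W_{\tilde\psi}f$ with $\tilde\psi\in S_\gamma$. By Part 1, the local Sobolev inequality and separation, $\mathsf S$ is bounded from $A^{p'}_{\alpha'}$ to this sequence space. The same inequality gives
$$\|\mathsf{JS}f-W_\psi f\|_{\mathbf L'}\le\epsilon(O)\|f\|_{p',\alpha'},\tag{7.1}$$
where $\epsilon(O)\to0$ as $O$ shrinks. For small $O$, Part 1 therefore yields $\|\mathsf Sf\|\approx\|f\|_{p',\alpha'}$.

The adjoint of the synthesis map sends $u\in C_c(D)$ to $\mathsf SP_\gamma u$. Here $P_\gamma u$ is a bounded function, so it lies in $A^{p'}_{\alpha'}$. Consequently, synthesis is bounded exactly when $P_\gamma$ is bounded on $L^{p'}_{\alpha'}$. By Theorem A, this is equivalent to (1.1).

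Now assume (1.1). Then $P_\gamma$ projects boundedly onto $A^p_\alpha$ and onto $A^{p'}_{\alpha'}$, so these spaces are dual to each other. The map $W_\psi:A^{p'}_{\alpha'}\to\mathbf L'$ has a bounded left inverse $\mathsf R$. To construct it, average right translates as in Part 1, divide by $W_11$, average over the compact stabilizer of $0$, and apply $P_\gamma$.

By (7.1), $\|\mathsf{RJS}-1\|<1$ when $O$ is small. So $\mathsf S$ has a bounded left inverse. Its adjoint, the synthesis map, therefore has a bounded right inverse. $\square$
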